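\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\nn}{\mathfrak n}
\newcommand{\lin}[1]{\langle #1\rangle}
\DeclareMathOperator{\wt}{wt}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Asymptotic Expansions at the Cusp]{Asymptotic Expansions of the Local Statistics of Gaussian $\beta$-Ensembles with External Source at the Cusp}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Where two intervals of the spectrum of a Gaussian matrix with external source merge, the eigenvalue density forms a cusp. The local statistics there converge to the Pearcey process for $\beta=2$. For $\beta=1$ they converge, at an unspecified polynomial rate, to a limit that has been constructed only as a distribution. We prove, for every $\beta>0$ and general sources, that correlation functions, gap probabilities and Janossy densities have complete, locally uniform asymptotic expansions in powers of $h\asymp N^{-1/4}$. The source enters through power sums only, and the expansion terms are generated by an exponential of universal linear operators. We express the first correction to the density linearly in derivatives of the limit, with polynomial coefficients, and show that the rate $N^{-1/4}$ cannot in general be improved by adjusting the scaling constants. In particular, the universal cusp correlation functions of real symmetric matrices are continuous functions.
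\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and notation}
We fix $\beta>0$ and write $\kappa=2/\beta$. The Gaussian $\beta$-ensemble with source $a\in\R^N$ and variance $t>0$ is the law at time $t$ of Dyson's Brownian motion
\begin{equation}\label{eq:DBM}
d\lambda_i=\sqrt\kappa\,dB_i+\sum_{j\ne i}\frac{ds}{\lambda_i-\lambda_j},\qquad \lambda(0)=a,
\end{equation}
which has a unique strong solution for all $\beta>0$ \cite{CL}. For $\beta=1,2,4$ it describes the spectrum of $\operatorname{diag}(a)$ plus a GOE, GUE or GSE matrix with off-diagonal variance $t$. We use two known facts about it.

\smallskip
\noindent(F1) The unordered particles have the density
\begin{equation}\label{eq:density}
|\Delta(\lambda)|^\beta e^{-\beta|\lambda|^2/4t}\,\mathcal B(\lambda),
\end{equation}
where $\Delta$ is the Vandermonde determinant and $\mathcal B$ is a multiple of the multivariate Bessel function ${}_0F_0^{(\kappa)}(\beta a/2t,\lambda)$. The density depends smoothly on $(a,t)$; see \cite{BF,Ro98,Dem}. The function $\mathcal B$ is the Laplace transform of a compactly supported positive measure on $\R^N$ \cite{Ro99}.

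\smallskip
\noindent(F2) \emph{Bordering} \cite[Appendix~A]{Fo}. Let $\lambda$ have source $(a_1,\dots,a_{N-1})$ and variance $t$. Take independent variables $g\sim\mathrm N(0,\kappa t)$ and $w_i$, the latter Gamma distributed with shape $1/\kappa$ and scale $\kappa$. Then the zeros of
\begin{equation}\label{eq:border}
z-a_N-g-\sum_{i=1}^{N-1}\frac{t\,w_i}{z-\lambda_i}
\end{equation}
form the ensemble with source $(a_1,\dots,a_N)$ and variance $t$.

\smallskip
Assuming $a_j\neq0$, and given a centering constant $u$, we put
\[
\varepsilon_j=-t/a_j,\qquad p_k=\sum_j\varepsilon_j^k,\qquad x_i=\lambda_i(t)-u.
\]
We call $(\varepsilon,t,u)$ a \emph{model}, and write $\E$ for its expectation and $P(x)$ for the symmetric density of its particles. Fix any $D\ge8$ and $\tau_0>0$. A model is \emph{critical with bound $h$} if
\begin{equation}\label{eq:critical}
\begin{gathered}
u=p_1,\qquad t=p_2-\tau,\qquad p_3=0,\qquad p_4=1,\\
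|\tau|\le\tau_0,\qquad \max_j|\varepsilon_j|\le h,\qquad N\le h^{-D}.
\end{gathered}
\end{equation}
Throughout, $h$ is sufficiently small. Then $\sum_j|\varepsilon_j|^k\le h^{k-4}$ for $k\ge4$, and $h^{-2}/2\le t\le h^{-D}$.

Conditions \eqref{eq:critical} describe a cusp in microscopic units. To see this, let $H=A+\sqrt s\,X$, where $X$ is a Gaussian matrix with off-diagonal variance $1/N$ and $A$ has eigenvalues $\alpha_j$.\footnote{For general $\beta$, run \eqref{eq:DBM} from $\alpha$ for the time $s/N$.} Put $m_k=N^{-1}\sum_j(\omega-\alpha_j)^{-k}$. Each bounded gap of the spectrum of $A$ contains exactly one $\omega$ with $m_3=0$. For this $\omega$, by Brownian scaling, the points
\[
x_i=\frac{N^{3/4}}{s\,m_4^{1/4}}\big(\lambda_i(H)-\omega-sm_1\big)
\]
form a model satisfying the first line of \eqref{eq:critical}, with
\begin{equation}\label{eq:macro}
\varepsilon_j=\frac{(Nm_4)^{-1/4}}{\omega-\alpha_j},\qquad p_k=\frac{m_k}{m_4^{k/4}}\,N^{1-k/4},\qquad \tau=\sqrt{\frac N{m_4}}\Big(m_2-\frac1s\Big).
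\end{equation}
If $|\omega-\alpha_j|\asymp1$ and $\tau=O(1)$, it is critical with $h\asymp N^{-1/4}$.

We study, for $b\in\R^k$ and a finite union $J$ of bounded intervals, the quantity
\begin{equation}\label{eq:rho}
\rho_k(b;J)=\frac{N!}{(N-k)!}\int_{(\R\setminus J)^{N-k}}P(b,x')\,dx'.
\end{equation}
It is the $k$-point correlation function $\rho_k(b)$ if $J=\emptyset$, the gap probability of $J$ if $k=0$, and a Janossy density if $b\in J^k$.

\subsection{Prior work}
For $\beta=2$, Br\'ezin and Hikami \cite{BH} found that the cusp is governed by the Pearcey kernel. The limit was proved for a symmetric two-valued source by Tracy and Widom \cite{TW} and by Bleher and Kuijlaars \cite{BK}, for an asymmetric one by Adler, Orantin and van Moerbeke \cite{AOM}, and for general sources by Capitaine and P\'ech\'e \cite{CP}. All these proofs rest on the determinantal structure. A quintic term of relative size $N^{-1/4}$ is visible in the saddle point analysis of \cite{AOM}.

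Universality of the cusp for Wigner-type matrices is due to Erd\H os, Kr\"uger and Schr\"oder \cite{EKS} for $\beta=2$, and to the same authors with Cipolloni \cite{CEKS} for $\beta=1$; correlated entries are treated in \cite{EHR}. For $\beta=1$, convergence holds against $C^1$ test functions at a rate $N^{-c(k)}$ with some small $c(k)>0$. Both \cite{CEKS} and \cite{EHR} leave open whether the limiting correlation functions are functions or only distributions. For general $\beta$, Forrester and Liu \cite{FL} obtained the cusp limit of averaged products of characteristic polynomials. We know of no published limit theorem for the particles themselves in that generality.

At the soft edge, finite-size corrections are much better understood; see \cite{FRS,LMZ} and the references there. In that setting the leading error can often be removed by recentering \cite{FT}.

\subsection{The new results}
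For every $\beta>0$ we prove a complete expansion
\begin{equation}\label{eq:intro1}
\rho_k(b;J)\sim\rho_k^\infty(b;J)+p_5\,\rho_{k,(5)}(b;J)+\big(p_6\,\rho_{k,(6)}(b;J)+p_5^2\,\rho_{k,(5,5)}(b;J)\big)+\cdots
\end{equation}
as $h\to0$ (Theorem~\ref{thm:pointwise}). It is locally uniform, also where points $b_i$ coincide. Its coefficients are continuous functions determined by $\beta$ and $\tau$ alone. By \eqref{eq:macro}, it proceeds in powers of $N^{-1/4}$. For smooth observables $\Phi$ it takes the form (Theorem~\ref{thm:smooth})
\begin{equation}\label{eq:intro2}
\E\,\Phi\sim\E_\infty\exp\Big(\sum_{k\ge5}\frac{p_k}{k}L_k\Big)\Phi,
\end{equation}
with recursively computable linear operators $L_k$.

The first correction to the density is (Theorem~\ref{thm:first})
\begin{equation}\label{eq:first}
\rho_{1,(5)}(x)=\frac15\,\frac{\partial}{\partial x}\Big(2x\,\frac{\partial}{\partial\tau}\int_0^x\rho_1^\infty(y)\,dy-\Big(\tau^2+2-\frac4\beta\Big)\rho_1^\infty(x)\Big).
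\end{equation}
It cannot be absorbed into the centering, the scale, or the parameter $\tau$. In the setting of \eqref{eq:macro}, the rate of convergence is therefore exactly $N^{-1/4}$ if $m_5$ stays away from zero, and it is $O(N^{-1/2})$ if $m_5=0$.

The results concern Gaussian ensembles and bounded windows. We give no closed formula for the limit itself.

\subsection{Proof strategy}
By (F2), appending an entry $e$ to $\varepsilon$ acts on the Stieltjes transform of the particles as a Markov operator $T(e)$, which is close to the identity. Its logarithmic derivative is a formal series $\sum_ke^{k-1}L_k$. Hence a deformation of the source changes $\E\Phi$ by $\sum_k\E L_k\Phi\,dp_k/k$. Among critical models, the terms $k=1,2$ are cancelled by the changes of $u$ and $t$, and the terms $k=3,4$ vanish. An entry $e=0$ has no effect, so that the dimension $N$ can also be changed continuously. This yields both the limit and \eqref{eq:intro2} in Part~I. The only a priori estimate needed is a local law, proved in Appendix~\ref{app}.

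In Part~II we pass to \eqref{eq:rho}. Near each point at which \eqref{eq:rho} is not a smooth observable, we isolate a small cluster of particles. By (F1), its conditional density is a power of the Vandermonde determinant times a function that is very nearly a polynomial. It then suffices to construct a smooth observable with finitely many prescribed moments.

Several of these devices have precedents. Lee and Schnelli \cite{LS} proved edge universality by deforming a source while keeping the edge parameters fixed. Najnudel and Vir\'ag \cite{NV} used interlacing steps with Gamma weights on the microscopic scale. Encoding configurations by Nevanlinna functions is central to the work of Huang and Zhang \cite{HZ}. The appendix follows the method of characteristics of Huang and Landon \cite{HL}.

\part*{Part I. Smooth Observables}

\section{Expansion of smooth observables at the cusp}

We encode a configuration by its \emph{state}
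\[
Y(z)=\sum_i\frac1{z-x_i}-\frac{z+u}{t}\qquad(z\in\CC\setminus\R).
\]
It maps the upper half-plane to the lower one, and $Y(\bar z)=\overline{Y(z)}$. By the Nevanlinna representation and Cauchy's estimate, every holomorphic $F$ with these two properties satisfies
\begin{equation}\label{eq:nev}
|F(z)|\le3\varpi(z)|F(i)|,\qquad |F'(z)|\le C\varpi(z)^2|F(i)|,\qquad \varpi(z):=\frac{1+|z|^2}{|\Im z|}.
\end{equation}

A \emph{basic observable} of degree $d\ge0$ is a function of the state of the form
\[
\Phi(Y)=\exp\Big(i\Re\int Y\,dK_0\Big)\int Y(z_1)\cdots Y(z_d)\,dK(z_1,\dots,z_d),
\]
where $K_0$ and $K$ are complex measures such that, for all $s\geq 1$,
\[
\|\Phi\|_s:=1+\int\varpi^s\,d|K_0|+\int\prod_l\varpi(z_l)^s\,d|K|<\infty.
\]
Let $\mathcal A$ be their linear span. We write $O_\Phi(\eta)$ for a quantity bounded by $C\|\Phi\|_s^s\,\eta$, where $C$ and $s$ depend only on the degree and on fixed parameters such as $\beta,D,\tau_0$ and the order of expansion.

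For real $\varphi\in C_c^\infty(-R,R)$, the standard almost analytic extension $\tilde\varphi$ \cite[Chap.~8]{DS} gives
\begin{equation}\label{eq:HS}
\lin\varphi:=\sum_i\varphi(x_i)=\int Y\,dK_\varphi,\qquad dK_\varphi=-\frac1\pi\bar\partial\tilde\varphi\,d^2z,\qquad \int\varpi^s\,d|K_\varphi|\le C_{R,s}\|\varphi\|_{C^{s+3}}.
\end{equation}
Thus $e^{i\lin\varphi}$ and all polynomials in smooth linear statistics belong to $\mathcal A$.

The letter $\mu$ always denotes a partition, possibly empty, whose parts are at least $5$. If $\mu$ has $n_k$ parts equal to $k$, we put
\[
\wt\mu=\sum_i(\mu_i-4),\qquad z_\mu=\prod_kk^{n_k}n_k!,\qquad p_\mu=\prod_ip_{\mu_i},\qquad L_\mu=L_{\mu_1}L_{\mu_2}\cdots.
\]
In a critical model, $|p_\mu|\le h^{\wt\mu}$.

\begin{theorem}\label{thm:smooth}
Let $\beta>0$, and let $L_k:\mathcal A\to\mathcal A$ be the operators defined in \eqref{eq:L} below. For each $\tau$ there is a linear functional $\E_\infty$ on $\mathcal A$ such that, for every fixed $n\ge0$,
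\begin{equation}\label{eq:smooth}
\E\,\Phi=\sum_{\wt\mu\le n}\frac{p_\mu}{z_\mu}\,\E_\infty L_\mu\Phi+O_\Phi(h^{n+1}),
\end{equation}
uniformly over basic observables and critical models with bound $h$. Moreover, $\E_\infty\Phi=O_\Phi(1)$ and $\partial_\tau\E_\infty\Phi=\frac12\E_\infty L_2\Phi$.
\end{theorem}

The proof occupies Sections~\ref{sec:T}--\ref{sec:proofsmooth}. From Lemma~\ref{lem:local} we take the bound
\begin{equation}\label{eq:apriori}
\E|Y(i)|^p\le C_{p,\delta}\,h^{-\delta}\qquad(p,\delta>0).
\end{equation}
It holds for critical models, and also after one entry of $\varepsilon$ is deleted with $t,u$ unchanged. By \eqref{eq:nev}, it implies $\E\Phi=O_\Phi(h^{-1/2})$.

\subsection{Expansion of the bordering operator}\label{sec:T}
With $w_i$ and $g$ as in (F2), let
\[
\tilde Y(z)=\sum_i\frac{w_i}{z-x_i}-\frac{z+u-g}{t},\qquad Y_e=Y+\partial_z\log(1-e\tilde Y),\qquad T(e)\Phi(Y)=\tilde\E\,\Phi(Y_e),
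\]
where $\tilde\E$ averages over $w$ and $g$. For $e=-t/a_N$, the function \eqref{eq:border} evaluated at $z+u$ equals $-a_N(1-e\tilde Y(z))$. So $Y_e$ is the state after bordering, and for fixed $t,u$,
\begin{equation}\label{eq:append}
\E_{(\varepsilon,e)}\Phi=\E_\varepsilon\,T(e)\Phi.
\end{equation}
The $r$-th cumulant of $w_i$ is $\kappa^{r-1}(r-1)!$. Hence the joint cumulant of $\tilde Y(z_1),\dots,\tilde Y(z_r)$ is a multiple of a divided difference, namely
\begin{equation}\label{eq:cumulant}
(-\kappa)^{r-1}(r-1)!\;Y[z_1,\dots,z_r].
\end{equation}
For $r=2$, the variance of $g/t$ accounts for the linear part of $Y$.

\begin{lemma}\label{lem:T}
Let $\Phi$ be a basic observable and $t\le h^{-D}$. Then $T(e)\Phi(Y)$ is smooth in $|e|\le h$, and
\[
\partial_e^jT(e)\Phi(Y)=O_\Phi\big((1+|Y(i)|)^{C}\big)\qquad(j=0,1,2,\dots).
\]
The Taylor coefficient $T_j\Phi$ of $e^j$ at $e=0$ is a sum of boundedly many basic observables of bounded degree. These do not depend on $N,t,u$, and each of their norms is $O_\Phi(1)$.
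\end{lemma}

\begin{proof}
Put $U_e=\tilde Y/(1-e\tilde Y)$. Since $\partial_eU_e=U_e^2$,
\begin{equation}\label{eq:dY}
\partial_e^jY_e=-(j-1)!\,(U_e^j)'\qquad(j\ge1).
\end{equation}
Because $1/U_e=1/\tilde Y-e$, the bounds \eqref{eq:nev} apply to $U_e$. If $h|\tilde Y(i)|\le1/2$, then $|U_e(i)|\le2|\tilde Y(i)|$. Otherwise, since $|\Im\tilde Y(i)|\ge1/t$,
\[
|U_e(i)|\le\frac{|\tilde Y(i)|^2}{|\Im\tilde Y(i)|}\le h^{-D}|\tilde Y(i)|^2\le2^D|\tilde Y(i)|^{D+2}.
\]
The exponential factor of $\Phi$ has modulus one. The chain rule therefore bounds $\partial_e^j\Phi(Y_e)$ by $O_\Phi((1+|Y(i)|+|\tilde Y(i)|)^C)$. The cumulants of order at least two of the real and imaginary parts of $\tilde Y(i)$ are $O(|\Im Y(i)|)$, so that $\tilde\E|\tilde Y(i)|^p\le C_p(1+|Y(i)|)^p$. This proves the first claim.

At $e=0$ we have $Y_0=Y$ and $U_0=\tilde Y$. By \eqref{eq:dY} and \eqref{eq:cumulant}, $T_j\Phi$ is the exponential factor of $\Phi$ times a sum of integrals, against $K$ and copies of $K_0$ and of its reflection, of products of divided differences of $Y$. Repeated nodes may occur. Write each divided difference as a Cauchy integral over the boundary of the union of the discs $|\zeta-z_l|\le|\Im z_l|/2$. Both the mass of the resulting measure and the size of $\varpi$ on its support are bounded by a constant times a power of $\prod_l\varpi(z_l)$. This proves the second claim.
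\end{proof}

We define $L_1,L_2,\dots$ by the formal identity $T'(e)=T(e)\sum_ke^{k-1}L_k$, that is, by
\begin{equation}\label{eq:L}
L_k=kT_k-\sum_{j=1}^{k-1}T_{k-j}L_j.
\end{equation}
From \eqref{eq:cumulant} we have $\tilde\E\tilde Y^2=Y^2-\kappa Y'$ and $\tilde\E\tilde Y^3=Y^3-3\kappa YY'+\kappa^2Y''$. This gives $L_kY=-Q_k(Y)'$ for $k=1,2,3$, where $Q_1(Y)=Y$ and
\begin{equation}\label{eq:Q}
Q_2(Y)=Y^2+(1-\kappa)Y',\qquad Q_3(Y)=Y^3+3(1-\kappa)YY'+\big(1-\tfrac32\kappa+\kappa^2\big)Y''.
\end{equation}
For a general observable, writing $\mathrm D$ for the derivative with respect to $Y$, we get
\begin{equation}\label{eq:L12}
L_1\Phi=-\mathrm D\Phi[Y'],\qquad L_2\Phi=-\mathrm D\Phi[Q_2(Y)']+\kappa\sum_i\mathrm D^2\Phi\big[(z-x_i)^{-2},(z-x_i)^{-2}\big].
\end{equation}

\subsection{Variation of the parameters}
For $G_s(z)=\sum_i(z-\lambda_i(s))^{-1}$, It\^o's formula gives
\begin{equation}\label{eq:ito}
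dG_s=-\tfrac12Q_2(G_s)'\,ds+\sqrt\kappa\sum_i\frac{dB_i}{(z-\lambda_i)^2}.
\end{equation}

\begin{lemma}\label{lem:vary}
Let $\Phi$ be a basic observable, and regard $\E\Phi$ as a function of $(\varepsilon,t,u)$.
\begin{enumerate}
\item[(i)] In every model, $\partial_u\E\Phi=-\E L_1\Phi$ and $\partial_t\E\Phi=-\frac12\E L_2\Phi$.
\item[(ii)] In every model, $\E L_{k_1}\cdots L_{k_r}\Phi$ is symmetric in $k_1,\dots,k_r$.
\item[(iii)] In a critical model with bound $h$, for each fixed $m$,
\[
\partial_{\varepsilon_j}\E\Phi=\sum_{k=1}^m\varepsilon_j^{k-1}\,\E L_k\Phi+O_\Phi\big(h^{-1/2}|\varepsilon_j|^m\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The first identity holds because $\partial_uY=Y'$. For the second we may take $u=0$, by translation. Start \eqref{eq:DBM} from the points $-1/\varepsilon_j$ and put $s=1/t$. By Brownian scaling, the state of the model has the law of $Y(z)=sG_s(sz)-sz$. Substituting into \eqref{eq:ito} gives
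\[
dY=-\tfrac12Q_2(Y)'\,\frac{ds}{s^2}+\sqrt\kappa\sum_i\frac{dB_i}{s\,(z-x_i)^2}.
\]
Since $ds/s^2=-dt$, the claim follows from It\^o's formula and \eqref{eq:L12}. For fixed $N$ all integrands are bounded, locally uniformly in $s$.

(ii) By \eqref{eq:append}, $\E\,T(e_1)\cdots T(e_r)\Phi$ is symmetric in $e_1,\dots,e_r$. By Lemma~\ref{lem:T} it has an asymptotic power series at the origin with coefficients $\E\,T_{j_1}\cdots T_{j_r}\Phi$. These are therefore symmetric, and the $L_k$ are polynomials in the $T_j$.

(iii) Lemma~\ref{lem:T} and \eqref{eq:L} give
\[
T'(e)\Phi=T(e)\sum_{k=1}^me^{k-1}L_k\Phi+O_\Phi\big(|e|^m(1+|Y(i)|)^C\big).
\]
Put $e=\varepsilon_j$, average in the model with $\varepsilon_j$ deleted, and use \eqref{eq:append} and \eqref{eq:apriori}.
\end{proof}

For a sequence $q=(q_5,q_6,\dots)$, let $S_n(q)=\sum_{\wt\mu\le n}q_\mu L_\mu/z_\mu$.

\begin{lemma}\label{lem:compare}
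Let $\varepsilon,\varepsilon'$ define critical models with bound $h$ and the same $\tau$, of possibly different dimensions, with power sums $p,p'$. Then
\[
\E_\varepsilon\Phi=\E_{\varepsilon'}S_n(p-p')\Phi+O_\Phi(h^{n+1/2}).
\]
\end{lemma}

\begin{proof}
For $0<\theta<1$, consider the concatenation
\[
\varepsilon(\theta)=\big(\theta^{1/4}\varepsilon,\,(1-\theta)^{1/4}\varepsilon'\big).
\]
It has $p_3(\theta)=0$ and $p_4(\theta)=1$. With $u=p_1(\theta)$ and $t=p_2(\theta)-\tau$, it is critical with bound $h$, after $D$ is increased by one. Its expectations $\E_\theta$ are smooth in $\theta$ by (F1). They tend to $\E_{\varepsilon'}$ as $\theta\to0$ and to $\E_\varepsilon$ as $\theta\to1$, because by Lemma~\ref{lem:T} deleting an entry $e$ changes an expectation by $O(|e|)$.

Differentiate $\E_\theta$ by Lemma~\ref{lem:vary}, with $m=n+4$. In the sum over $j$ of the formulas (iii), the operator $L_k$ acquires the coefficient $\dot p_k/k$. By (i), the terms $k=1,2$ cancel against the contributions of $\dot u=\dot p_1$ and $\dot t=\dot p_2$. The terms $k=3,4$ vanish.

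Now put $q=p-p(\theta)$. By (ii), we have $\partial S_n/\partial q_k=k^{-1}L_kS_{n+4-k}$ under the expectation. Hence
\begin{multline*}
\frac{d}{d\theta}\,\E_\theta S_n(q)\Phi=\sum_{k=5}^{n+4}\frac{\dot p_k}{k}\,\E_\theta L_k\big(S_n(q)-S_{n+4-k}(q)\big)\Phi\\
+O_\Phi\Big(h^{-1/2}\sum_j|\varepsilon_j(\theta)|^{n+4}|\dot\varepsilon_j(\theta)|\Big).
\end{multline*}
The coefficients of $S_n(q)-S_{n+4-k}(q)$ are $O(h^{n+5-k})$. Each $\varepsilon_j(\theta)$ is monotone, so $\int_0^1|\dot p_k|\,d\theta\le2h^{k-4}$, and the integral of the last sum is at most $2h^{n+1}$. Integrating over $\theta$ proves the lemma.
\end{proof}

\subsection{Proof of the expansion}\label{sec:proofsmooth}
Let $\E_j$ belong to the \emph{standard} critical model with $16^j$ entries, half of them $2^{-j}$ and half $-2^{-j}$. Lemma~\ref{lem:compare} with $n=0$ gives $\E_j\Phi-\E_{j+1}\Phi=O_\Phi(2^{-j/2})$. Hence $\E_\infty\Phi:=\lim_j\E_j\Phi$ exists uniformly in $|\tau|\le\tau_0$, with
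\[
\E_\infty\Phi=O_\Phi(1),\qquad \E_j\Phi=\E_\infty\Phi+O_\Phi(2^{-j/2}).
\]
The formula for $\partial_\tau\E_\infty$ is the limit of Lemma~\ref{lem:vary}(i).

Given a critical model with bound $h$, choose $j$ with $2^{-j}\asymp h^{2n+2}$. After enlarging $D$, apply Lemma~\ref{lem:compare} to this model and the $j$-th standard one, with $n+1$ in place of $n$. We may then replace $\E_j$ by $\E_\infty$, replace $p'$ by zero, and drop the terms of weight $n+1$, each at the cost $O_\Phi(h^{n+1})$. This proves Theorem~\ref{thm:smooth}.\qed

\part*{Part II. Correlation Functions and Gap Probabilities}

\section{Pointwise expansion at the cusp}

\begin{theorem}\label{thm:pointwise}
Let $\beta>0$. There are functions $\rho_{k,\mu}(b;J)$, determined by $\beta$ and $\tau$, such that for fixed integers $n,k,q\ge0$ and fixed $R>0$,
\begin{equation}\label{eq:pointwise}
\rho_k(b;J)=\sum_{\wt\mu\le n}p_\mu\,\rho_{k,\mu}(b;J)+O(h^{n+1}).
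\end{equation}
This holds uniformly over critical models with bound $h$, points $b\in[-R,R]^k$, and unions $J\subset[-R,R]$ of at most $q$ intervals. The coefficients are jointly continuous in $\tau$, $b$ and the endpoints of $J$.

As $h\to0$ with $\tau$ fixed, the particles converge in law to a simple point process. The leading terms $\rho_k^\infty:=\rho_{k,\emptyset}$ are its correlation functions, gap probabilities and Janossy densities.
\end{theorem}

Integration over $b$ gives expansions of the joint law of the particle counts in finitely many intervals. The proof is given in Sections~\ref{sec:palm}--\ref{sec:proofpointwise}. We note that $P$ again has the form \eqref{eq:density}, since the shift by $u$ can be absorbed into the Laplace transform $\mathcal B$.

\subsection{A bound for weighted correlation functions}\label{sec:palm}
Put $\nn(x)=1+\sum_i(1+x_i^2)^{-1}$, so that $\nn\le1+|Y(i)|$.

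\begin{lemma}\label{lem:palm}
For fixed $m,p,R$, uniformly over critical models with bound $h$ and $y\in[-R,R]^m$,
\[
\frac{N!}{(N-m)!}\int P(y,x')\,\nn(x')^p\,dx'\le C.
\]
\end{lemma}

\begin{proof}
Regard $P$ as a function $f$ of one variable $y\in[-R,R]$. Let $d_l=y-x_l$ be the differences to the other particles, and let $\nn$ refer to those particles. By Cauchy--Schwarz, $\mathcal B$ is log-convex. Hence, if $f(y)>0$,
\[
f(y+s)f(y-s)\ge f(y)^2\,e^{-\beta s^2/2t}\prod_l|1-s^2/d_l^2|^\beta.
\]
For $0\le s\le1/\nn$, the factors with $|d_l|>2$ have a product bounded from below, since $\sum_{|d_l|>2}d_l^{-2}\le C\nn$. The product of the other factors $1-s^2/d_l^2$ is a polynomial of degree at most $C\nn$ with value $1$ at $s=0$. By Markov's inequality for polynomials, its modulus is at least $1/2$ on a subinterval of $[0,1/\nn]$ of length $c\nn^{-3}$, located at its maximum. There $f(y+s)+f(y-s)\ge cf(y)$. Thus
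\[
f(y)\le C\nn^3\int_{y-1}^{y+1}f.
\]
Apply this to each of the $m$ variables in turn. At most $C\nn$ particles lie in $[-R-1,R+1]$, so the quantity in the lemma is at most $C\,\E\,\nn^{4m+p}$. This is bounded by Theorem~\ref{thm:smooth}, since the even powers of $|Y(i)|$ are basic observables.
\end{proof}

\subsection{Smoothing by matching moments}

\begin{lemma}\label{lem:smoothing}
Fix $M>0$ and $0<\gamma<1$. For $b,J$ as in Theorem~\ref{thm:pointwise}, there is a function $\Psi_h$ of the configuration such that
\[
\rho_k(b;J)=\E\,\Psi_h+O(h^M)
\]
for all critical models with bound $h$. It does not depend on the model, and is a sum of boundedly many terms $H(\lin{\varphi_1},\dots,\lin{\varphi_l})$. Here $l$ and the supports of $H$ and $\varphi_i$ are uniformly bounded, and for all $s$,
\[
\|H\|_{C^s}\le C_sh^{-k\gamma},\qquad \|\varphi_i\|_{C^s}\le C_sh^{-s\gamma}.
\]
\end{lemma}

\begin{proof}
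\emph{Step 1: choice of scales.} Call the $b_i$ and the endpoints of $J$ \emph{marked points}; there are at most $q'=k+2q$ of them. Fix an integer $I\ge2M/\gamma$ and put
\[
\sigma=\frac{\gamma}{2(I+q'^2)},\qquad r_j=h^{\gamma/2+j\sigma}\ge h^\gamma\qquad(0\le j\le I+q'^2).
\]
We can select $I$ indices $j<I+q'^2$ for which no distance between marked points lies in $(r_{j+1},r_j]$. From now on only these indices are used.

For such a $j$, the marked points split into groups $g$ of diameter at most $r_{j+1}$, at mutual distances larger than $r_j$. Choose a point $c_g$ in each group, and let $d(x)$ be the distance from $x$ to the nearest $c_g$. With $r_-=4r_{j+1}$ and $r_+=r_j/8$, we divide the line into
\[
\text{the inner region }\{d<r_-\},\quad\text{the buffer }\{r_-\le d\le r_+\},\quad\text{the outer region }\{d>r_+\}.
\]
The $j$-th \emph{ring} is $\{r_-/2\le d\le2r_+\}$. Its points have distance between $r_{j+1}$ and $r_j/4$ from the set of marked points. So the rings are disjoint, and those of index smaller than $j$ lie in the outer region of $j$.

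Fix a smooth function $0\le\vartheta\le1$ supported in $(-1,1)$ with $\vartheta(0)=1$. Fix a smooth $f\ge0$ that equals $1$ for $1\le|x|\le2$ and is supported in $1/2\le|x|\le3$, and let $f_g(x)=f((x-c_g)/r_-)$. Let $f_{\rm out}\ge0$ be a smooth cutoff that equals $1$ where $2r_-\le d\le r_+$ and is supported where $r_-\le d\le2r_+$. Then
\[
\chi_j=\vartheta(\lin{f_{\rm out}})\prod_g\vartheta(\lin{f_g})
\]
equals $1$ if the ring is empty, and vanishes unless the buffer is empty.

\smallskip
\emph{Step 2: reduction to bounded clusters.} Insert into \eqref{eq:rho} the partition of unity
\[
1=\sum_j\psi_j+\prod_j(1-\chi_j),\qquad\psi_j=\chi_j\prod_{i<j}(1-\chi_i).
\]
The last product vanishes unless all $I$ rings are occupied. That forces $I$ of the particles $x'$ into a set of measure $O(h^{\gamma/2})$. By Lemma~\ref{lem:palm} with $m=k+I$, its contribution is $O(h^{I\gamma/2})=O(h^M)$. For the same reason we may discard, in the term $\psi_j$, the configurations with $I$ or more inner particles besides the $b_i$.

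It remains to treat a fixed $j$ and fixed numbers $m_g$ of inner particles near $c_g$, counting the $b_i$, with $k\le m:=\sum_gm_g\le k+I$. Write $y=(y^g)_g$ for the inner particles, which range over a cube $\mathcal Q\subset\R^m$ with center $c$ and half-width $r_-$. From now on $x'$ denotes the outer particles. Put
\[
F_{x'}(y)=P(y,x')\Big/\prod_g|\Delta(y^g)|^\beta.
\]
The contribution in question has the form
\begin{equation}\label{eq:contribution}
\frac{N!}{(N-m)!}\int_{\rm outer}\Big(\int_{\mathcal Q}F_{x'}\,d\ell\Big)\Omega(x')\,dx',\qquad \Omega=\vartheta(\lin{f_{\rm out}})\,1_{\{x'\cap J=\emptyset\}}\prod_{i<j}(1-\chi_i).
\end{equation}
The positive measure $\ell$ freezes $k$ coordinates at the $b_i$. Up to a combinatorial constant, it integrates the others over the complement of $J$ against $\prod_g|\Delta(y^g)|^\beta\vartheta(\lin{f_g})$. It depends neither on $x'$ nor on the model.

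\smallskip
\emph{Step 3: matching moments.} On $\mathcal Q$, let
\[
d\nu=\prod_g\frac{|\Delta(y^g)|^\beta\,\vartheta(\lin{f_g})}{m_g!}\,dy.
\]
Let $\mathcal V$ be the space of polynomials of degree at most $n_0$ in $\hat y=(y-c)/r_-$ that are symmetric within each group; $n_0$ is chosen below. There is a unique $\Pi\in\mathcal V$ with
\[
\int v\,\Pi\,d\nu=\int v\,d\ell\qquad(v\in\mathcal V).
\]
In the variable $\hat y$, the measure $\nu$ is a multiple of a fixed measure whose density is positive on an open set. The mass of $\ell$ is $O(r_-^{-k})$ times that of $\nu$. So the coefficients of $\Pi$ are $O(r_-^{-k})$, and both $\ell$ and $\Pi\nu$ have bounded total variation.

Replacing $\ell$ by $\Pi\nu$ turns \eqref{eq:contribution} into the expectation of
\begin{equation}\label{eq:Psi}
\psi_j\cdot1_{\{\text{the inner counts are }m_g\}}\cdot1_{\{\text{no outer particle lies in }J\}}\cdot\Pi(\hat y).
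\end{equation}
Where $\psi_j\ne0$, the buffer is empty. There the inner counts, the inner power sums in $\hat y$, and the number of outer particles in $J$ all agree with smooth linear statistics, obtained by cutting off inside the buffer on the scale $r_-$. For the last of these we use that the endpoints of $J$ are inner points. The indicators can then be written with $\vartheta$. The function $\Pi$ is a polynomial in the power sums, which are bounded by $m$. After expanding the product in $\psi_j$, we see that \eqref{eq:Psi} has the asserted form. Let $\Psi_h$ be the sum of \eqref{eq:Psi} over $j$ and $(m_g)$.

\smallskip
\emph{Step 4: the error of the replacement.} First consider those $x'$ with $\nn(x')>h^{-\sigma/2}$. Both $\int F_{x'}\,d\ell$ and $\int F_{x'}|\Pi|\,d\nu$ are integrals of $P(y,x')$ against measures in $y$ of mass $O(r_-^{m-k})=O(1)$. By Lemma~\ref{lem:palm} with large $p$, these $x'$ contribute $O(h^M)$.

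Now let $\nn(x')\le h^{-\sigma/2}$, and write $F_{x'}=\mathcal B\,e^{S}$. The function $S$ collects the Gaussian weight and all logarithmic interactions except those within a group. It extends holomorphically to the polydisc of radius $r_+/2$ about $c$, with second derivatives $O(\nn(x')/r_+^2)$. Put $r=h^{\sigma/2}r_+\ge h$. On the polydisc of radius $mr$, the function $S$ differs by $O(1)$ from its affine Taylor polynomial $S_1$, which has real coefficients.

Like $\mathcal B$, the function $F_1=\mathcal Be^{S_1}$ of $y$ is the Laplace transform of a positive measure. So $|F_1(y)|\le F_1(\Re y)$, and $F_1$ is convex on $\R^m$. On the polydisc of radius $r$, it is therefore bounded by its maximum over the vertices $y_*$ of the real box $c+\prod_{i=1}^m[-ir,ir]$. At a vertex, any two coordinates differ by at least $r$. Hence, on that polydisc,
\[
|F_{x'}|\le Ch^{-\beta m^2}\sum_{y_*}P(y_*,x').
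\]
The Taylor polynomial of $F_{x'}$ of degree $n_0$ at $c$ belongs to $\mathcal V$, so that $\ell-\Pi\nu$ annihilates it. Since $r_-/r=32h^{\sigma/2}$, Cauchy's estimates give
\[
\Big|\int F_{x'}\,d(\ell-\Pi\nu)\Big|\le Ch^{\sigma(n_0+1)/2-\beta m^2}\sum_{y_*}P(y_*,x').
\]
Integrate over $x'$ by Lemma~\ref{lem:palm}, and choose $n_0$ so large that the exponent exceeds $M$.
\end{proof}

\subsection{Proof of the expansion}\label{sec:proofpointwise}
Apply Lemma~\ref{lem:smoothing} with $M=n+1$. Fourier inversion of the functions $H$ writes $\Psi_h$ as a superposition of basic observables $e^{i\lin\varphi}$. By \eqref{eq:HS}, the expansion \eqref{eq:smooth} then holds for $\Psi_h$ with the error
\[
O\big(h^{n+1-\gamma(k+s(s+3))}\big).
\]
Here $s$ is the exponent in Theorem~\ref{thm:smooth} for degree zero, which does not depend on $\gamma$. Taking $\gamma$ small, we obtain numbers $c_\mu(h)$, independent of $\varepsilon$, such that
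\begin{equation}\label{eq:provisional}
\rho_k(b;J)=\sum_{\wt\mu\le n}p_\mu\,c_\mu(h)+O(h^{n+1/2})
\end{equation}
for all critical models with bound $h$ and parameter $\tau$.

To remove the dependence of $c_\mu$ on $h$, we test \eqref{eq:provisional} on enough models. Let $\pi$ be a finitely supported probability measure on $[-\frac14,\frac14]\setminus\{0\}$. For each atom $\xi$, take $\lfloor\pi(\{\xi\})(\xi h)^{-4}\rfloor$ entries equal to $\xi h$. Their third power sum $p_3$ is $O(h^{-1})$. Append $\lceil|p_3|h^{-6}\rceil$ equal entries whose cubes cancel it; they have modulus at most $h^2$. Finally, rescale all entries by a factor $1+o(1)$ to make $p_4=1$. The resulting model has $N=O(h^{-7})$, is critical with every bound $h'\in[h/2,h]$, and satisfies
\[
h^{4-l}p_l\to\int\xi^{l-4}\,d\pi\qquad(l\ge5,\ h\to0).
\]
The vectors of the first $n$ moments of such measures fill a set with nonempty interior, on which distinct monomials are linearly independent. So there are finitely many $\pi$ for which the square matrix $(h^{-\wt\mu}p_\mu)_{\pi,\mu}$ has a bounded inverse as $h\to0$.

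Subtracting \eqref{eq:provisional} for $h$ and $h'$ on these models gives
\[
c_\mu(h)-c_\mu(h')=O(h^{n+1/2-\wt\mu})\qquad(h/2\le h'\le h).
\]
Thus $c_\mu(h)$ converges at this rate to a limit $\rho_{k,\mu}(b;J)$, which may replace it in \eqref{eq:provisional}. The same matrix shows that the coefficients of such an expansion are unique, hence independent of $n$ and of all choices made. It also exhibits them as uniform limits of linear combinations of the continuous functions \eqref{eq:rho}. So they are continuous and bounded. Using the result for $n+1$ gives \eqref{eq:pointwise}.

Finally, the moments of $\nn$ are bounded and $\E e^{i\lin\varphi}$ converges for every test function $\varphi$. Hence the particles converge in law, and local particle counts are uniformly integrable to every power. The limit therefore has the correlation functions $\rho_k^\infty(b)$. In particular it is simple and almost surely avoids the endpoints of $J$, which identifies $\rho_k^\infty(b;J)$ as well. This proves Theorem~\ref{thm:pointwise}.\qed

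\begin{remark}
Reflection replaces $\varepsilon$ by $-\varepsilon$. By uniqueness, $\rho_{k,\mu}(-b;-J)=(-1)^{\wt\mu}\rho_{k,\mu}(b;J)$. So the gap probability of a symmetric interval expands in powers of $N^{-1/2}$ for every source in \eqref{eq:macro}.
\end{remark}

\subsection{Comments on prior work}
By the main theorem of \cite{CEKS}, the universal distributions $p^{\rm GOE}_{k,\alpha}$ are the weak limits of the correlation functions of $\operatorname{diag}(1,\dots,1,-1,\dots,-1)+\sqrt s\,X$, with equal multiplicities and $s=1+O(N^{-1/2})$. By \eqref{eq:macro} this model is critical, with $\tau\to-\alpha$. Theorem~\ref{thm:pointwise} thus shows that $p^{\rm GOE}_{k,\alpha}$ is the continuous function $\rho_k^\infty$ for $\beta=1$ and $\tau=-\alpha$. This answers the question left open in \cite{CEKS,EHR}. For $\beta=2$, the limit is the Pearcey process \cite{TW,BK}.

\section{Functional form of the first correction}

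\begin{theorem}\label{thm:first}
Formula \eqref{eq:first} holds for all $\beta>0$ and $\tau$, with derivatives in the sense of distributions. Moreover, given $\beta$ and $\tau$, there are $R,c,C>0$ such that
\begin{equation}\label{eq:lower}
\sup_{|x|\le R}\Big|\rho_1(x)-\sigma\rho_1^\infty(\sigma x+\xi)\big|_{\tau=\tau'}\Big|\ge c|p_5|-Ch^2
\end{equation}
for all critical models with bound $h$ and parameter $\tau$, and all $(\sigma,\xi,\tau')$ within distance $c$ of $(1,0,\tau)$.
\end{theorem}

For example, if $A$ has two eigenvalues with fixed unequal proportions, then $m_3=0$ forces $m_5\neq0$. The rate $N^{-1/4}$ is then attained, however the scaling constants are adjusted.

In the proof we write $F\equiv\tilde F$ if $\int F\,dK_\varphi=\int\tilde F\,dK_\varphi$ for all test functions $\varphi$. For a rational $F$ with real poles, this integral is the sum of the residues of $\varphi F$, with $\varphi$ replaced by its Taylor series at each pole. In particular, polynomials are $\equiv0$. We abbreviate $Q_k=Q_k(Y)$.

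\subsection{Two identities for the limit}
Translating the source translates the particles, and $\partial_{a_j}=t^{-1}\varepsilon_j^2\partial_{\varepsilon_j}$. Hence $\sum_j\varepsilon_j^2\partial_{\varepsilon_j}\E\lin\varphi=t\,\E L_1\lin\varphi$. Insert Lemma~\ref{lem:vary}(iii) with $m=3$, use \eqref{eq:critical}, and let $h\to0$. This gives
\begin{equation}\label{eq:string0}
\E_\infty(L_3Y+\tau L_1Y)\equiv0.
\end{equation}

The second identity comes from the vector field $V=\sum_i\lambda_i^2\partial_i$. Let $\mathcal G$ be the generator of \eqref{eq:DBM}. On symmetric polynomials, $\mathcal G=\frac\kappa2\sum_i\mathcal D_i^2$ and $V=\sum_i\lambda_i^2\mathcal D_i$, where the Dunkl operators $\mathcal D_i$ commute and satisfy $[\sum_j\mathcal D_j^2,\lambda_i]=2\mathcal D_i$ \cite{Du}. So the third commutator of $\mathcal G$ with $V$ vanishes, and
\begin{equation}\label{eq:conj}
Ve^{t\mathcal G}=e^{t\mathcal G}\Big(V-tW+\frac{t^2}2[\mathcal G,W]\Big),
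\end{equation}
where
\[
W=[\mathcal G,V]=\sum_i\Big(2\kappa\lambda_i\partial_i^2+\Big(\kappa+1-N+\sum_{j\ne i}\frac{4\lambda_i}{\lambda_i-\lambda_j}\Big)\partial_i\Big).
\]
By the Gaussian tails in (F1), the identity \eqref{eq:conj} extends from power sums to the statistics $\sum_je^{i\xi\lambda_j}$. By Fourier inversion it then extends to all $\lin\varphi$.

For $G(z)=\sum_i(z-\lambda_i)^{-1}$ we have $\mathcal GG=-\frac12Q_2(G)'$, and direct differentiation gives
\begin{gather*}
VG=-(z^2G)'+N,\qquad WG=-\big(2zQ_2(G)+(1-\kappa-N)G\big)',\\
\mathcal G(G^2)=2G\,\mathcal GG-\tfrac16\kappa G''',\qquad W(G^2)=2G\,WG-\tfrac23\kappa zG'''-2\kappa G''.
\end{gather*}
These formulas combine to $[\mathcal G,W]G=-2Q_3(G)'$. Thus \eqref{eq:conj} says
\[
\sum_ja_j^2\partial_{a_j}\E G\equiv-\E\big(t^2Q_3(G)-2tzQ_2(G)+z^2G-t(1-\kappa-N)G\big)'.
\]
Substituting $a_j^2\partial_{a_j}=t\,\partial_{\varepsilon_j}$ and $G(z+u)=Y(z)+(z+u)/t$ turns this into
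\[
\sum_j\partial_{\varepsilon_j}\E Y\equiv-\E\big(tQ_3+(z+u)Q_2+(N+2-2\kappa)Y\big)'.
\]
By Lemma~\ref{lem:vary}(iii) with $m=5$, the left side equals $\E(NL_1+p_1L_2+p_2L_3+L_5)Y$ up to $O(h^{1/2})$, after integration against $K_\varphi$. The terms containing $N$, $p_1$ and $p_2$ cancel between the two sides. Letting $h\to0$ and using \eqref{eq:string0}, we get
\begin{equation}\label{eq:string2}
\E_\infty L_5Y\equiv-\E_\infty\big(zQ_2+(\tau^2+2-2\kappa)Y\big)'.
\end{equation}

Let $\jmath$ be the distribution $\varphi\mapsto\E_\infty\int Q_2\,dK_\varphi$. It is odd, by the reflection symmetry of the standard models, and Theorem~\ref{thm:smooth} gives $\jmath'=-2\partial_\tau\rho_1^\infty$. Hence $\jmath=-2\partial_\tau\int_0^x\rho_1^\infty$. By uniqueness of the expansion coefficients, $\int\varphi\,\rho_{1,(5)}=\frac15\E_\infty L_5\lin\varphi$. So \eqref{eq:string2} reads
\[
5\rho_{1,(5)}=-\big(x\jmath+(\tau^2+2-2\kappa)\rho_1^\infty\big)',
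\]
which is \eqref{eq:first}.

\subsection{Optimality of the rate}
We claim that the four distributions
\begin{equation}\label{eq:four}
(\rho_1^\infty)',\qquad\partial_\tau\rho_1^\infty,\qquad(x\rho_1^\infty)',\qquad\rho_{1,(5)}
\end{equation}
are linearly independent. By \eqref{eq:string2}, a nontrivial relation would give constants $c_i$, not all zero, with
\[
f(z):=\E_\infty\big(c_1Y+c_2Q_2+c_3zY+c_4zQ_2\big)'\equiv0.
\]
The function $f$ is holomorphic off the real axis, and $|f|\le C\varpi^C$. The relation $f\equiv0$ says that its two distributional boundary values agree, so $f$ is entire. By the maximum principle, applied to $(z^2-r^2)^{C}f(z)$ on the discs $|z|\le r$ with an integer $C$, it grows polynomially. Hence $f$ is a polynomial.

Now let $\Lambda\to\infty$, and take a standard model with bound $h\asymp\Lambda^{-C_1}$. For $C_1$ large, Theorem~\ref{thm:smooth} shows that replacing $\E_\infty$ by $\E$ changes $f(i\Lambda)$ by $O(\Lambda^{-1})$. Let $y_0(z)$ be the cube root of $z$ in Lemma~\ref{lem:local}. That lemma and Cauchy's formula give
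\[
Y^{(l)}(i\Lambda)=y_0^{(l)}(i\Lambda)+O(\Lambda^{-l})\quad\text{in }L^2.
\]
So the expectations of $Y'$, $Q_2'$, $(zY)'$, $(zQ_2)'$ at $i\Lambda$ are asymptotic to the derivatives of $y_0,y_0^2,y_0^4,y_0^5$. Therefore $|f(i\Lambda)|\asymp\Lambda^\alpha$ for some $\alpha\in\{\pm\frac13,\pm\frac23\}$. This is impossible for a polynomial, and the claim follows.

Choose four test functions on which the distributions \eqref{eq:four} are independent, and put $\delta=|\sigma-1|+|\xi|+|\tau'-\tau|$. Test the difference in \eqref{eq:lower} against them. By Theorem~\ref{thm:smooth} and Taylor's formula, it then equals
\[
p_5\,\rho_{1,(5)}-(\sigma-1)(x\rho_1^\infty)'-\xi(\rho_1^\infty)'-(\tau'-\tau)\partial_\tau\rho_1^\infty+O(h^2+\delta^2).
\]
The supremum in \eqref{eq:lower} is thus at least $c'(|p_5|+\delta)-C(h^2+\delta^2)$. For small $\delta$ this proves Theorem~\ref{thm:first}.\qed

\appendix
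\section{A local law along one characteristic}\label{app}

For $\Im z>0$, let $y_0(z)$ be the cube root of $z$ with argument in $(-2\pi/3,-\pi/3)$.

\begin{lemma}\label{lem:local}
Fix $p,\delta>0$. Consider a critical model with bound $h$, possibly with one entry of $\varepsilon$ deleted. If $h^{-\delta}\le\Lambda\le h^{-1}$ and $|z-i\Lambda|\le\Lambda/2$, then
\[
\E|Y(z)-y_0(z)|^p\le C.
\]
Moreover, \eqref{eq:apriori} holds.
\end{lemma}

\begin{proof}
For $|y|\le1/2h$, the conditions \eqref{eq:critical} give
\[
Z(y):=-u-ty+\sum_j\frac{\varepsilon_j}{1-\varepsilon_jy}=\tau y+y^3+O\big(h(1+|y|^4)\big).
\]
On the circle $|y-y_0(z)|=1$ we have $|y^3-z|\ge c\Lambda^{2/3}$ and $Z(y)-y^3=O(\Lambda^{1/3})$. By Rouch\'e's theorem, there is a $y$ with $Z(y)=z$ and $|y-y_0(z)|<1$.

With $G_s$ as in \eqref{eq:ito}, define the characteristic
\[
z_0=-ty,\qquad z_s=z_0+sG_0(z_0)\qquad(0\le s\le t).
\]
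Then $z_t=z+u$. The process $X_s=G_s(z_s)-G_0(z_0)$ satisfies $X_0=0$ and $X_t=Y(z)-y$. Put $\eta=\Im z\asymp\Lambda$, and
\[
v=-\Im G_0(z_0)=|\Im y|-\eta/t\ge1,\qquad\eta_s=\Im z_s=\eta+(t-s)v.
\]
Note that $\log(\eta_0/\eta)=O(\log h^{-1})$. By \eqref{eq:ito},
\[
X_s=-\int_0^sG_r'(z_r)X_r\,dr+R_s,\qquad R_s=\frac{\kappa-1}2\int_0^sG_r''(z_r)\,dr+M_s,
\]
where $M$ is a martingale with $d\langle M,\bar M\rangle_s=\kappa\sum_i|z_s-\lambda_i|^{-4}\,ds$.

Stop the process when $|X_s|$ first reaches $\eta/\eta_s$. Up to that time,
\[
\sum_i|z_s-\lambda_i|^{-2}=\frac{|\Im G_s(z_s)|}{\eta_s}\le\frac v{\eta_s}+\frac\eta{\eta_s^2}\le\frac{2v}{\eta_s}.
\]
Since $d\eta_s=-v\,ds$, it follows for $r\le s$ that
\[
\int_r^s|G'|\le\log\frac{\eta_r}{\eta_s}+1,\qquad\int_0^s|G''|\le\frac4{\eta_s},\qquad\langle M,\bar M\rangle_s\le\frac\kappa{\eta_s^2}.
\]
Apply the exponential martingale inequality on each of the $O(\log h^{-1})$ dyadic ranges of $\eta_s$. Outside an event of probability $O(e^{-c\eta}\log h^{-1})$, we get $|R_s|\le\sqrt\eta/\eta_s$ up to the stopping time. Gronwall's inequality then gives
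\[
|X_s|\le\frac{\sqrt\eta}{\eta_s}+\int_0^s\frac{\sqrt\eta}{\eta_r}\cdot\frac{2v}{\eta_r}\cdot\frac{3\eta_r}{\eta_s}\,dr\le\frac{C\sqrt\eta\,\log h^{-1}}{\eta_s}<\frac\eta{\eta_s}.
\]
So the process is not stopped, $|X_t|\le1$, and $|Y(z)-y_0(z)|\le2$. The exceptional probability is smaller than every power of $h$, while $|Y(z)|\le Ch^{-D}$ always. This proves the first claim.

Applying \eqref{eq:nev} to $\zeta\mapsto Y(\Lambda\zeta)$ gives $|Y(i)|\le6\Lambda|Y(i\Lambda)|$. Hence $\E|Y(i)|^p\le C\Lambda^{4p/3}$. Taking for $\Lambda$ a sufficiently small power of $h^{-1}$ yields \eqref{eq:apriori}.
\end{proof}

\end{document}
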